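# The conformal bootstrap for Liouville Conformal Field Theory on even-dimensional spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** In two dimensions, Liouville Conformal Field Theory is solved by the conformal bootstrap, whose proof rests on reflection positivity. In even dimension $d\ge4$ the theory has been constructed, but its pairing of states is indefinite and its operator content has remained unknown.

We prove that its four-point function has an asymptotic expansion in conformal blocks to all orders, at every subcritical coupling. The coefficients are products of three-point structure constants, up to the contribution of a discrete exceptional set. At weak coupling this set is absent up to any prescribed order. We also prove the reflection relation of vertex operators below an explicit threshold, and show that at strong coupling it fails above that threshold.

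## 1 Introduction

### 1.1 The conformal bootstrap in higher dimension

The mathematical study of two-dimensional Liouville Conformal Field Theory (LCFT in what follows) went through three stages. David, Kupiainen, Rhodes and Vargas constructed the correlation functions [DKRV]. Kupiainen, Rhodes and Vargas computed the three-point function [KRV]. Guillarmou, Kupiainen, Rhodes and Vargas then proved the conformal bootstrap [GKRV], which identifies the local fields of the theory and expresses the four-point function through structure constants.

The theory in higher even dimension was proposed by Levy and Oz [LO], and a formula for its three-point function was put forward in [FP]. Cerclé [Cer] carried out the first stage on the sphere. Later work has dealt with other manifolds [DHKS], random distances [DGZ] and the semi-classical limit [GKS]. Having shown that vertex operators are primary fields, Cerclé raises the problem of describing the theory algebraically. To our knowledge, no operator product expansion has been established for it in any dimension $d>2$.

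The two-dimensional proof cannot be repeated. It applies the spectral theorem to the generator of dilations and organizes the spectrum with the Virasoro algebra. When $d\ge4$ this generator is not self-adjoint, and the symmetry algebra is finite-dimensional.

### 1.2 The formalism of the bootstrap and main results

Let $\gamma\in(0,\sqrt{2d})$ be the coupling constant and set $Q=\frac d\gamma+\frac\gamma2$. The vertex operator $V_\alpha$ has dimension $\Delta_\alpha=\alpha(Q-\frac\alpha2)$. The bootstrap predicts a formula of the form

$$|x|^{\Delta_{\alpha_1}+\Delta_{\alpha_2}}\langle V_{\alpha_1}(0)V_{\alpha_2}(x)V_{\alpha_3}(e)V_{\alpha_4}(\infty)\rangle\sim\frac1{2\pi}\sum_{\mathcal O}\int_0^\infty C^{34}_{\mathcal O}(Q+iP)\,C^{21}_{\mathcal O^*}(Q-iP)\,g_{\frac{Q^2+P^2}2+n,\ell}(x)\,dP.\tag{1.1}$$

Here $\mathcal O$ runs over the primary fields of spin $\ell$ obtained by multiplying $e^{(Q+iP)\phi}$ by a polynomial containing $n$ derivatives of the field $\phi$. The $C$ are three-point structure constants and $g$ is the conformal block. We prove the following.

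- **The expansion (Theorem 4.2).** For every even $d\ge4$ and every $\gamma$, formula (1.1) holds to all orders as $x\to0$, up to terms attached to a discrete set $\Sigma$ depending only on $d$ and $\gamma$. The fields involved are meromorphic continuations of probabilistically defined ones. The underlying expansion (Theorem 3.4) allows any number of insertions.
- **The exceptional set (Theorem 4.3).** It never contributes at leading order. Given any order, it does not contribute up to that order when $\gamma$ is small.
- **Reflection (Theorem 4.4).** The relation $V_{Q+iP}=S(P)V_{Q-iP}$ holds for $|P|<2$. When $\gamma>2$ it fails for $|P|>2$, and $V_\alpha$ is not meromorphic at $\alpha=Q\pm2i$. This has no two-dimensional counterpart.

Our expansion is asymptotic. We do not prove that it converges, nor that $\Sigma$ is empty, and we obtain no closed formula for the structure constants.

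The overall scheme comes from [GKRV]: build eigenfunctions from a resolvent, continue them to a region where they are probabilistic, and prove Ward identities there. In place of self-adjointness we use Fredholm theory for a transfer operator. Exceptional points of the continuous spectrum are a classical feature of non-self-adjoint problems [Sch]. To exclude them we rotate the cosmological constant into the complex plane, in the spirit of [AC].

## 2 Radial quantization in higher dimension

This section turns correlation functions into matrix elements of a semigroup and describes the free theory. Throughout, $d=2m\ge4$ and $\mu>0$. We write $G(x,y)=-\ln|x-y|$, $\iota x=x/|x|^2$, and $\mathbb B$ for the open unit ball. A compactly supported measure or distribution $\nu$ has total mass $\bar\nu$ and potential $G\nu$.

### 2.1 Probabilistic background

Let $\mathbf P$ be the $\sigma$-finite law of the Gaussian field $X$ with covariance $G$, whose additive constant is distributed according to Lebesgue measure. It is Möbius invariant. Let $M_\phi=\lim\varepsilon^{\gamma^2/2}e^{\gamma\phi_\varepsilon}dx$ be the Gaussian Multiplicative Chaos. We use three standard facts [RV, Cer].

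- For a Möbius map $\psi$, the chaos of $\phi\circ\psi+Q\ln|\psi'|$ is the pull-back of $M_\phi$.
- Once the additive constant is fixed, the mass of a bounded open set has finite moments of all orders below $2d/\gamma^2$, negative orders included.
- This mass keeps a small positive moment when weighted by $|y-y_0|^{-\gamma\alpha}$ with $\alpha<Q$.

For a test function $\rho$ put $\mathcal E_\rho=\exp(\langle\rho,X\rangle-\frac12\langle\rho,G\rho\rangle)$. For $\nu=\sum\alpha_i\delta_{x_i}$ define

$$\langle F\,V_\nu\,V_{\alpha_\infty}(\infty)\rangle=\mathbf E\big[\mathcal E_\rho F(\phi)e^{-\mu M_\phi(\mathbb R^d)}\big],\qquad\phi=X+G(\nu-\rho),\quad\bar\rho=\bar\nu+\alpha_\infty-2Q,\tag{2.1}$$

and set $\prod_iV_{\alpha_i}(x_i)=\prod_{i<j}|x_i-x_j|^{-\alpha_i\alpha_j}V_\nu$. By the Cameron–Martin theorem, (2.1) does not depend on $\rho$, so it is translation invariant. These are the correlation functions of [Cer]; see Appendix A.1.

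### 2.2 The transfer semigroup

Write $x=e^{-t}\theta$ and expand $X=\sum X_{\ell j}(t)Y_{\ell j}(\theta)$ in spherical harmonics, with $Y_{00}=1$. In degree $\ell$ one has $|x|^d(-\Delta)^m=\prod_{k=0}^{m-1}(-\partial_t^2+(\ell+2k)^2)$. Hence the processes $\prod_{k=0}^{m-1}(\partial_t+\ell+2k)X_{\ell j}$ are independent white noises of equal intensity, and

$$\xi_t=\big(\partial_t^iX_{\ell j}(t)\big)_{0\le i<m}$$

is a Markov process. We write $\xi_t=(c_t,\omega_t)$ with $c_t=X_{00}(t)$. The process $\omega_t$ is stationary and Gaussian, with one-time law $\mathbb P$.

The inversion reverses time. It acts on $\xi_0$ by the involution $\Theta$ which changes the sign of odd derivatives. Set

$$\mathcal H=L^2(dc\otimes\mathbb P),\qquad\mathcal H_\beta=e^{\beta\min(c,0)}\mathcal H,\qquad(F,F')=\int F(\Theta\xi)F'(\xi)\,dc\,d\mathbb P.$$

This bilinear form is symmetric and indefinite, and it puts $\mathcal H_\beta$ and $\mathcal H_{-\beta}$ in duality. With $\phi=X-Q\ln|x|$, define

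$$T_tF=\mathbf E\big[e^{-\mu M_\phi(e^{-t}<|x|<1)}F(\xi_t)\,\big|\,\xi_0\big].\tag{2.2}$$

This is a strongly continuous contraction semigroup on $\mathcal H$. By time reversal it is symmetric for $(\cdot,\cdot)$. We write $T^0_t$ for the case $\mu=0$.

The next estimate is proved in Appendix A.2. For a random variable $Y$ we put $\|Y\|_{r,c}=\mathbf E[|Y|^r\mid c_0=c]^{1/r}$.

**Lemma 2.1.** *Let $\tau>0$. The law of $(c_\tau-c_0,\omega_0,\omega_\tau)$ has a density $p$ with respect to $du\otimes\mathbb P\otimes\mathbb P$. For some $q>2$ and all $N$, one has $\int e^{N|u|}p^q<\infty$, locally uniformly in $\tau$. One can take $q$ arbitrarily large if $\tau$ is large.*

*Moreover there is $r<\infty$ such that the kernel $k_Y(c,c')$ of $F\mapsto\mathbf E[YF(\xi_\tau)|\xi_0]$, an operator on $L^2(\mathbb P)$, satisfies*

$$\int e^{N|c-c'|}\,\|k_Y(c,c')\|_{HS}^2\,dc'\le C_N\|Y\|_{r,c}^2.\tag{2.3}$$

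By Cauchy–Schwarz, such an operator is bounded when $\|Y\|_{r,c}$ is bounded, and Hilbert–Schmidt when $\|Y\|_{r,c}$ is square integrable in $c$. The same holds with exponential weights. In particular $T_t$ is bounded on every $\mathcal H_\beta$, locally uniformly in $t>0$.

Now let $\nu$ be supported in $\mathbb B$ and put $\nu_Q=\nu-Q\delta_0$. Choose a test function $\rho$ on $\mathbb B\setminus\{0\}$ such that $G\rho=G\nu_Q$ near and outside the unit sphere. To obtain one, smooth out $G\nu_Q$ inside $\mathbb B$, making it constant near $0$, and apply the inverse of $G$, a multiple of $(-\Delta)^m$. The *state* associated with a bounded functional $F$ of the field in $\mathbb B$ is

$$\Psi[FV_\nu]=\mathbf E\big[\mathcal E_\rho F(\phi)e^{-\mu M_\phi(\mathbb B)}\,\big|\,\xi_0\big],\qquad\phi=X+G(\nu-\rho).\tag{2.4}$$

The function $h=\mathbf E[X|\xi_0]$ is polyharmonic in $\mathbb B$, meaning that $\Delta^mh=0$. Let $G-H$ be the conditional covariance of $X$ in $\mathbb B$, so that $H$ is smooth and polyharmonic in each variable. The Cameron–Martin theorem gives

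$$\Psi[FV_\nu]=\Psi^0[\nu]\;\mathbf E\big[F(\phi)e^{-\mu M_\phi(\mathbb B)}\big|\xi_0\big],\qquad\Psi^0[\nu]=e^{\langle\nu_Q,h\rangle-\frac12\langle\nu_Q,H\nu_Q\rangle},\tag{2.5}$$

where now $\phi=X+G\nu-H\nu_Q$.

**Lemma 2.2.**

1. *One has $\Psi[V_\nu]\in\mathcal H_\beta$ for $\beta<\bar\nu-Q$.*
2. *One has $T_t\Psi[V_\nu]=e^{t(\bar\nu-Q)^2/2}\Psi[V_{\nu^t}]$, where $\nu^t$ is the image of $\nu$ under $x\mapsto e^{-t}x$.*
3. *If $A,A'$ are products of vertex operators and bounded functionals in $\mathbb B$, then $(\Psi[A'],\Psi[A])=\langle\iota A'\cdot A\rangle$. Here $\iota V_\alpha(x)=|x|^{-2\Delta_\alpha}V_\alpha(\iota x)$ and $\iota V_\alpha(0)=V_\alpha(\infty)$, and functionals are transported by $\phi\mapsto\phi\circ\iota-2Q\ln|x|$.*

*Proof.* The function $\Psi^0[\nu]$ is $e^{(\bar\nu-Q)c}$ times a log-normal variable. The second factor in (2.5) is at most $1$, and decays faster than any exponential as $c\to+\infty$ by the negative moments. This gives the first item. The second follows from the Markov property and $\langle\rho^t,G\rho^t\rangle=\langle\rho,G\rho\rangle+t\bar\rho^2$.

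For the third, let $\nu',\rho'$ be the measures attached to $A'$, and let $\nu''$ be $\nu'$ without its atom at $0$. Use $\rho+\iota_*\rho'$ in (2.1), and recall that $G(\iota x,\iota y)=G(x,y)+\ln|x|+\ln|y|$. Up to the additive constant $\langle\nu''-\rho',\ln|\cdot|\rangle$, the field is then that of (2.4) inside $\mathbb B$, and the inverted field of $A'$ outside.

Absorb this constant in the Lebesgue measure and apply the Markov property. The remaining deterministic factor is

$$\exp\big(-(\bar\rho+\bar\rho')\langle\nu'',\ln|\cdot|\rangle-\langle\nu',\Gamma\nu\rangle\big),\qquad\Gamma(x',x)=-\tfrac12\ln\big(1-2x\cdot x'+|x|^2|x'|^2\big).$$

It combines with the powers $|x_i-x_j|^{-\alpha_i\alpha_j}$ to give a factor $|x'|^{2\Delta_{\alpha'}}$ for each vertex operator $V_{\alpha'}(x')$ of $A'$ with $x'\ne0$. ∎

### 2.3 Free fields and conformal blocks

The formula for $\Psi^0[\nu]$ makes sense for complex distributions $\nu$. Let $\mathcal D$ be the space of distributions at $0$ of total mass zero, modulo those which vanish on polyharmonic functions. Evaluated on $h$, its elements are exactly the finite linear combinations of the coordinates of $\omega$.

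The *Fock space* $\mathcal F=\operatorname{Sym}\mathcal D=\bigoplus_n\mathcal F_n$ is graded by the total number $n$ of derivatives, called the *level*. We always write $\alpha=Q+a$. For $f=\eta_1\cdots\eta_k$ set

$$\Psi^0_{a,f}=\partial_{s_1}\cdots\partial_{s_k}\Psi^0\big[\alpha\delta_0+\textstyle\sum s_i\eta_i\big]\big|_{s=0}.$$

This is $e^{ah(0)}$ times a polynomial in $\omega$ whose top-degree part is a nonzero multiple of $f$. For $f\in\mathcal F_n$, Lemma 2.2 with $\mu=0$ gives $T_t^0\Psi^0_{a,f}=e^{t(a^2/2-n)}\Psi^0_{a,f}$.

When $\bar\nu+\bar\nu'=2Q$, a Gaussian computation gives

$$\mathbb E\big[\Psi^0[\nu'](\Theta\xi)\,\Psi^0[\nu](\xi)\big]=e^{\langle\nu',\Gamma\nu\rangle}.\tag{2.6}$$

Since $\Gamma(0,\cdot)=0$, the pairing $\langle f',f\rangle=\mathbb E[\Psi^0_{-a,f'}(\Theta\xi)\Psi^0_{a,f}(\xi)]$ does not depend on $a$. Different levels are orthogonal. The functions $e^{-ac}\Psi^0_{a,f}$ span a dense subspace of $L^2(\mathbb P)$, so the pairing is nondegenerate. From now on $\sum_f$ runs over a basis of $\mathcal F_n$, with dual basis $f^*$.

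The operator $T_\tau^0$ commutes with translations of $c$. It acts on $e^{ac}L^2(\mathbb P)$ through an entire family $T^0_\tau(a)$ of operators on $L^2(\mathbb P)$, which are compact by Lemma 2.1. Their norm has Gaussian decay in $\operatorname{Im}a$ on vertical strips, because $c_\tau-c_0$ has positive variance given $\omega_0$ and $\omega_\tau$.

We have just exhibited a complete system of eigenvectors. Hence the nonzero spectrum of $T^0_\tau(a)$ consists of the semisimple eigenvalues $e^{\tau(a^2/2-n)}$, with spectral projections

$$\Pi_n(a)=\sum_f\big(e^{-ac}\Psi^0_{a,f}\big)\otimes\big(e^{ac}\Psi^0_{-a,f^*}\big),\qquad\|\Pi_n(a)\|\le C_ne^{C_n|a|^2}.\tag{2.7}$$

Möbius maps preserve polyharmonic functions, and they act on vertex operators by

$$\psi\cdot V_\nu=e^{(Q-\bar\nu/2)\langle\nu,\ln|\psi'|\rangle}V_{\psi_*\nu}.$$

Differentiating in $\psi$ and $\nu$ makes $\mathcal F$ a module $\mathcal F^\alpha$ over the conformal algebra, depending polynomially on $\alpha$. Level $n$ has dimension $\Delta_\alpha+n$. The translations $\mathsf P_i$ raise the level and the special conformal generators lower it. A vector killed by the latter is called *primary*.

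The pairing between $\mathcal F^{2Q-\alpha}$ and $\mathcal F^\alpha$ is invariant, with the inversion exchanging raising and lowering operators. This follows from (2.6) and the identity $|\psi x-\psi y|^2=|\psi'(x)||\psi'(y)||x-y|^2$.

We need the following consequence of [EHW]. The generalized Verma module with lowest dimension $\Delta$ and $SO(d)$ highest weight $(\ell_1,\dots)$ has a nondegenerate Shapovalov form when $\Delta>\ell_1+d-2$.

**Lemma 2.3.** *For real $P$, the module $\mathcal F^{Q+iP}$ is the direct sum of the Verma modules generated by its primaries. These primaries pair nondegenerately with those of $\mathcal F^{Q-iP}$.*

*Proof.* A primary of level $n$ has $\ell_1\le n$ and dimension at least $Q^2/2+n>d+\ell_1$. Its Shapovalov form is therefore nondegenerate.

We argue by induction on the level. By invariance, descendants of primaries of different levels are orthogonal, and those of primaries of equal level pair through the Shapovalov form. So the pairing is nondegenerate on the descendants of level $n$. Their orthogonal space is the space of primaries of level $n$, which is therefore a complement on which the pairing is nondegenerate. ∎

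Let $\mathcal Y_\ell$ be the space of spherical harmonics of degree $\ell$. A *primary of spin $\ell$ and level $n$* is an $O(d)$-equivariant linear map $\mathcal O$ from $\mathcal Y_\ell$ to the primaries in $\mathcal F_n$. Dual bases are defined by $\langle\mathcal O_i^*(Y'),\mathcal O_j(Y)\rangle=\delta_{ij}\int YY'$.

On the Verma module generated by $\mathcal Y_\ell$ in dimension $\Delta$, consider the functionals

$$w_y^\delta(\mathsf P^\kappa Y)=(-\partial_y)^\kappa\big(|y|^{-\Delta-\delta}Y(y/|y|)\big).$$

Write $\Delta_i=\Delta_{\alpha_i}$ and $\hat x=x/|x|$, and fix a unit vector $e$. The *conformal block* is

$$g_{\Delta,\ell}(x)=\sum_{k\ge0}|x|^{\Delta+k}\big\langle w_e^{\Delta_3-\Delta_4},w_{\hat x}^{\Delta_2-\Delta_1}\big\rangle_k,\tag{2.8}$$

where the bracket is the contraction at level $k$ with the inverse Shapovalov form. This is the usual block [DO]. Only finitely many terms of the series matter at each order below.

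## 3 Spectral analysis of the interacting theory

We now study the resolvent of $T=T_\tau$ for a fixed $\tau>0$. We write $T^0=T^0_\tau$, $z=e^{-\tau\lambda}$ and $\chi=\mathbf 1_{c<0}$.

### 3.1 The resolvent

The operator $W=T\chi-\chi T^0$ is of the type considered in Lemma 2.1, with $Y=e^{-\mu M}\chi(c_\tau)-\chi(c_0)$ and $M$ the mass in (2.2). The inequality $1-e^{-\mu M}\le(\mu M)^{1/s}$ and the Gaussian tails of $c_\tau-c_0$ give, for all $s\ge1$ and all $N$,

$$\|Y\|_{s,c}\le Ce^{\gamma c/s}\quad(c\le0),\qquad\|Y\|_{s,c}\le C_Ne^{-Nc}\quad(c\ge0).$$

So $W$ is compact from $e^{\beta c}\mathcal H$ to $\mathcal H_\beta$. The negative moments show in the same way that $T(1-\chi)$ is compact on $\mathcal H_\beta$. Hölder's inequality with $s=4$ gives, whatever the value of $\tau$,

$$W\Psi^0_{a,f}\in\mathcal H_\beta\qquad\text{for all }\beta<\operatorname{Re}a+\gamma/4.\tag{3.1}$$

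For $\beta\le0$ let $\mathcal R_\beta=\{-w^2/2:|\operatorname{Re}w|\le|\beta|\}$. This is a parabolic region, reduced to $[0,\infty)$ when $\beta=0$.

**Proposition 3.1.** *For $\beta\le0$, the resolvent $R(z)=(z-T)^{-1}$ on $\mathcal H_\beta$ is meromorphic outside $\{0\}\cup e^{-\tau\mathcal R_\beta}$. It has no pole with $|z|>e^{\tau\beta^2/2}$.*

*Proof.* The excluded set is star-shaped about $0$, so its complement is connected. On this complement the resolvent $R^0_\beta(z)$ of $T^0$ on $e^{\beta c}\mathcal H$ exists. It is the multiplier $(z-T^0(a))^{-1}$ on the line $\operatorname{Re}a=\beta$. With $R^0=R^0_\beta$, put

$$E=\chi R^0\chi+z^{-1}(1-\chi),\qquad K=WR^0\chi+z^{-1}T(1-\chi).\qquad\text{Then}\quad(z-T)E=1-K.\tag{3.2}$$

The operator $K$ is compact and tends to $0$ as $z\to\infty$. By the analytic Fredholm theorem, $E(1-K)^{-1}$ is meromorphic. It equals the resolvent for large $z$, so it is a two-sided inverse wherever it is finite. The last claim follows from $0\le T\le T^0$ and $\mathcal H_\beta=e^{\beta c}\mathcal H+\mathcal H$. ∎

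### 3.2 Vertex operators with complex weight and their descendants

**Proposition 3.2.** *For each $n$ there is a connected open set $\mathcal U_n\subset\{\operatorname{Re}a<0\}$ containing $\{-\gamma/4<\operatorname{Re}a<0,\ \operatorname{Im}a\ne0\}$ and all points of large modulus in that half-plane. On it there is a meromorphic family $\Psi_{a,f}$, linear and $O(d)$-equivariant in $f\in\mathcal F_n$, with the following properties.*

1. *For all $t>0$, $T_t\Psi_{a,f}=e^{t(a^2/2-n)}\Psi_{a,f}$.*
2. *The set $\mathcal U_0$ is the whole half-plane, and $\Psi_a:=\Psi_{a,1}$ equals $\Psi[V_\alpha(0)]$ for real $a<0$.*
3. *Let $k\ge\max(n,1)$ and $\nu_y=\frac\alpha k\sum_{j=1}^k\delta_{y_j}$. If $a$ is real and sufficiently negative, then $\Psi[V_{\nu_y}]$ is $C^k$ near $y=0$. Every $\Psi^0_{a,f}$ is a derivative of order $n$ of $\Psi^0[\nu_y]$ at $y=0$, and the same derivative of $\Psi[V_{\nu_y}]$ is $\Psi_{a,f}$.*

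*Proof.* Put $\lambda=n-a^2/2$. We look for $\beta\le0$ with $\beta<\operatorname{Re}a+\gamma/4$ and $\lambda\notin\mathcal R_\beta$. Such a $\beta$ exists exactly when

$$\operatorname{Re}\sqrt{a^2-2n}>\max(0,-\operatorname{Re}a-\gamma/4).$$

This holds on the two regions in the statement, whose union is connected, and on the whole half-plane if $n=0$.

Take $\tau\in2^{-\mathbb N}$ with $|\operatorname{Im}\lambda|<\pi/\tau$. Then $z\notin e^{-\tau\mathcal R_\beta}$, and by (3.1) we may define

$$\Psi_{a,f}=\chi\Psi^0_{a,f}+R(z)W\Psi^0_{a,f}.\tag{3.3}$$

Away from the poles, this is the unique solution of $T\Psi=z\Psi$ with $\Psi-\chi\Psi^0_{a,f}\in\mathcal H_\beta$. By uniqueness it does not change when $\tau$ is halved or $\beta$ is varied. So the local definitions agree.

For real $a<0$, the small positive moment of the chaos shows that $\Psi[V_\alpha(0)]-\chi\Psi^0_{a,1}\in\mathcal H_\beta$ for some $\beta\in(a,0]$. Lemma 2.2 and uniqueness give item 2.

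For item 3, the Taylor coefficients of $\nu_y$ are multiples of the power sums $\sum_jy_j^\kappa$. The monomials of total degree at most $k$ in these sums are linearly independent, so every $f\in\mathcal F_n$ is obtained by a derivative of order $n$.

Appendix A.3 shows that $\Psi[V_{\nu_y}]$ is $C^k$, and that its derivatives differ from those of $\chi\Psi^0[\nu_y]$ by elements of $\mathcal H_\beta$ for every $\beta<a+\gamma/4$. By Lemma 2.2, a derivative of order $n$ at $y=0$ is an eigenvector of every $T_t$, with eigenvalue $e^{-t\lambda}$. Uniqueness gives item 3, and item 1 follows by analytic continuation. ∎

Because of item 1, formula (3.3) holds near the imaginary axis for every $\tau>0$, with $\beta=0$.

### 3.3 The continuous spectrum

For $\lambda\notin[0,\infty)$ put $a_n=-\sqrt{2(n-\lambda)}$, so that $\operatorname{Re}a_n<0$. At $\lambda\pm i0$ with $\lambda>n$, this becomes $\pm iP_n$, where $P_n=\sqrt{2(\lambda-n)}$. For real $\lambda$ and small $\beta>0$, we call a function *$\pm$-outgoing* if it is a linear combination of the $\chi\Psi^0_{\mp iP_n,f}$ plus an element of $\mathcal H_\beta$.

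**Proposition 3.3.** *Let $\lambda_0\ge0$ and let $\beta>0$ be small. The restrictions of $R$ to $\pm\operatorname{Im}\lambda>0$ extend to meromorphic functions $R_\pm$ of $\sqrt{\lambda-\lambda_0}$ near $0$, as operators from $\mathcal H_\beta$ to $\mathcal H_{-\beta}$. The states $\Psi_{a_n,f}$ with $n\le\lambda_0$ extend in the same way, and for $F\in\mathcal H_\beta$*

$$R_\pm F+\sum_{n\le\lambda_0}\frac1{\tau za_n}\sum_f\chi\Psi^0_{-a_n,f}\,(\Psi_{a_n,f^*},F)\in\mathcal H_\beta.\tag{3.4}$$

*For $\lambda>0$ outside a locally finite set, every $\pm$-outgoing solution of $Tu=zu$ vanishes, and*

$$(R_+-R_-)F=\sum_{n<\lambda}\frac i{\tau zP_n}\sum_f\Psi_{iP_n,f}\,(\Psi_{-iP_n,f^*},F).\tag{3.5}$$

*Proof.* Take $\beta$ small and $\lambda$ close to $\lambda_0$. The poles of $(z-T^0(a))^{-1}$ in the strip $|\operatorname{Re}a|\le\beta$ are then the $\pm a_n$ with $n\le\lambda_0$. Indeed, any other solution of $a^2/2\in n-\lambda+\frac{2\pi i}\tau\mathbb Z$ in the strip would have an imaginary part of order at least $1/\beta$, which is incompatible with $\operatorname{Re}(a^2/2)\ge-\operatorname{Re}\lambda$.

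Moving the line of integration from $\operatorname{Re}a=0$ to $\operatorname{Re}a=\beta$ and using (2.7), we find for the resolvent $R^0$ on $\mathcal H$

$$R^0\chi F=R^0_\beta\chi F-\sum_{n\le\lambda_0}\frac1{\tau za_n}\sum_f\Psi^0_{-a_n,f}\,(\chi\Psi^0_{a_n,f^*},F).$$

The first term is holomorphic near $\lambda_0$. The second has finite rank and continues meromorphically in $\sqrt{\lambda-\lambda_0}$ from either side.

By (3.1), the operator $K$ of (3.2) thus continues as a family of compact operators on $\mathcal H_\beta$ with finite-rank principal parts. For generic non-real $\lambda$, the operator $1-K$ is injective on $\mathcal H$, hence invertible on $\mathcal H_\beta$. The meromorphic Fredholm theorem [GS] continues $R=E(1-K)^{-1}$, and (3.3) continues the states.

To prove (3.4), we show that $(1-K^t)\Psi=\chi\Psi^0$. Here $\Psi=\Psi_{a_n,f}$, $\Psi^0=\Psi^0_{a_n,f}$, and $K^t$ is the transpose for $(\cdot,\cdot)$. Take $\lambda$ non-real. Transposing (3.2) gives $E(z-T)=1-K^t$ on $\mathcal H$. Hence

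$$(1-K^t)\Psi-\chi\Psi^0=EW\Psi^0-K^t\chi\Psi^0=\chi R^0(T^0\chi-\chi T^0)\Psi^0=\chi R^0(z-T^0)(1-\chi)\Psi^0.$$

Since $(1-\chi)\Psi^0\in\mathcal H$, the right-hand side is $\chi(1-\chi)\Psi^0=0$. Inserting this identity in $R=E(1-K)^{-1}$ gives (3.4).

For non-real $\lambda$ the functions $\chi\Psi^0_{-a_n,f}$ belong to $\mathcal H$. So $E(z-T)u=(1-K^t)u$ holds, by continuation, for every outgoing $u$. This proves the uniqueness statement wherever $1-K$ is invertible.

Finally, by (3.3) and (3.4), $\Psi_{iP_n,f}-\chi\Psi^0_{iP_n,f}$ is $+$-outgoing. By (3.4) again, the difference between the two sides of (3.5) is a $+$-outgoing solution of $Tu=zu$. It therefore vanishes. ∎

Let $Z_\tau$ consist of the poles of $R$ outside $[0,1]$, together with the points $e^{-\tau\lambda_0}$, $\lambda_0\ge0$, at which $R_+$ or $R_-$ has a pole. By Propositions 3.1 and 3.3 it is finite outside every disc centred at $0$. We define the *exceptional set* by

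$$\Sigma=\{\lambda\in\mathbb C:\ e^{-\lambda}\in Z_1,\ e^{-\sqrt2\lambda}\in Z_{\sqrt2}\}.$$

It is finite in every left half-plane. It does not depend on $\mu$, because changing $\mu$ amounts to translating $c$.

The states $\Psi_{\pm iP,f}$ can be unbounded only where $\lambda=P^2/2+n$ lies in $\Sigma$. At such points $\lambda_0$ we use Hadamard's finite part, denoted p.f. It is obtained by removing the set $|\lambda-\lambda_0|<\eta$, expanding in $\eta^{1/2}$ and $\ln\eta$, and keeping the constant term.

**Theorem 3.4.** *Let $A,B\in\mathcal H_\beta$ with $\beta>0$, and let $\Lambda\notin\operatorname{Re}\Sigma$. As $t\to\infty$,*

$$\begin{aligned}(A,T_tB)={}&\frac1{2\pi}\sum_n\sum_f\ \mathrm{p.f.}\!\int_{P>0,\ P^2/2+n<\Lambda}e^{-t(P^2/2+n)}(A,\Psi_{iP,f})(\Psi_{-iP,f^*},B)\,dP\\&+\sum_{\lambda\in\Sigma,\ \operatorname{Re}\lambda<\Lambda}e^{-t\lambda}q_\lambda(t)+O\big(e^{-\Lambda t}\|A\|\|B\|\big),\end{aligned}$$

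*where the $q_\lambda$ are polynomials depending bilinearly on $A$ and $B$.*

*Proof.* Increasing $\Lambda$ slightly, we may assume that it is not an integer and that the circle $|z|=e^{-\tau\Lambda}$ avoids $Z_\tau$ for $\tau=1$ and $\tau=\sqrt2$. Write $t=k\tau+s$ with $s\in[\tau,2\tau)$, so that

$$(A,T_tB)=\frac1{2\pi i}\oint z^k\,(A,R(z)T_sB)\,dz.$$

Contract the contour onto this circle, the two sides of the segment $[e^{-\tau\Lambda},1]$, and small circles around the points of $Z_\tau$.

The first circle contributes $O(e^{-\Lambda t})$. By (3.5), the relation $d\lambda=P_n\,dP_n$ and Proposition 3.2(1), the segment contributes the integral in the statement. As the radii of the small circles tend to zero, the constant terms of their contributions have the form $z^k$ times a polynomial in $k$ of bounded degree.

Let $D(t)$ be $(A,T_tB)$ minus the finite-part integral. We have shown that $D=D_\tau+O(e^{-\Lambda t})$, where $D_\tau$ is locally bounded and satisfies a recurrence $\pi_\tau(\mathsf S_\tau)D_\tau=0$. Here $\mathsf S_\tau$ is the shift by $\tau$, and $\pi_\tau$ is a polynomial whose roots lie in $Z_\tau\cap\{|z|>e^{-\tau\Lambda}\}$.

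The function $\pi_1(\mathsf S_1)D_{\sqrt2}$ is $O(e^{-\Lambda t})$ and satisfies the recurrence with step $\sqrt2$, so it vanishes. Now $D_{\sqrt2}$ is a finite sum of terms $e^{-\lambda t}t^j$ with $\sqrt2$-periodic coefficients. Expand these in Fourier series and apply $\pi_1(\mathsf S_1)$. Only the exponents in $\Sigma$ survive. Thus $D_{\sqrt2}$ has the announced form almost everywhere, and we conclude by continuity of $D$. ∎

## 4 The conformal bootstrap

We now group the terms of Theorem 3.4 into conformal blocks, and then examine the exceptional set and the reflection relation.

### 4.1 Ward identities and the block expansion

Let $\alpha_3,\alpha_4<Q$ with $\alpha_3+\alpha_4>Q$. For $|x|>1$ and $a$ on or near the imaginary axis, define the three-point function

$$\Omega^{34}_x(f)=|x|^{-2\Delta_3}\big(\Psi[V_{\alpha_4}(0)V_{\alpha_3}(\iota x)],\Psi_{a,f}\big).$$

For $f=1$, it is the meromorphic continuation of $\langle V_\alpha(0)V_{\alpha_3}(x)V_{\alpha_4}(\infty)\rangle$. It is $O(d)$-equivariant. By Lemma 2.2 and Proposition 3.2 it is homogeneous in $x$ of degree $\Delta_4-\Delta_3-\Delta_\alpha-n$, and we extend it to all $x\ne0$ accordingly.

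**Lemma 4.1.** *One has $\Omega^{34}_x(\mathsf P_if)=-\partial_{x_i}\Omega^{34}_x(f)$.*

*Proof.* Let $A=\zeta(\langle\varrho,\phi\rangle)V_{\alpha_3}(x)V_{\alpha_4}(\infty)$. Here $\varrho$ is a smooth probability density compactly supported outside $\overline{\mathbb B}$, and $\zeta$ is a compactly supported cutoff. Let $A_v$ be the translate of $A$ by a small vector $v$.

Thanks to the cutoff, $\Psi[\iota A_v]$ belongs to every $\mathcal H_\beta$, locally uniformly in $v$. Hence $\Omega_v(f)=(\Psi[\iota A_v],\Psi_{a,f})$ is meromorphic on all of $\mathcal U_n$.

Take $k=n+1$ and $a$ very negative. Translation invariance of (2.1) gives $\langle A_vV_{\nu_y}\rangle=\langle AV_{\nu_{y-v}}\rangle$. Differentiate in $y$ and use Proposition 3.2(3), noting that $\mathsf P_i$ is the sum of the $i$-th partial derivatives in $y_1,\dots,y_k$. We obtain

$$\Omega_v(f)-\Omega_0(f)=-\sum_iv_i\int_0^1\Omega_{sv}(\mathsf P_if)\,ds.$$

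This identity continues analytically to the vicinity of the imaginary axis. There we let $\zeta\uparrow1$. By dominated convergence the states converge in $\mathcal H_\beta$ for $\beta<\alpha_3+\alpha_4-Q$, which proves the lemma. ∎

By equivariance, $\Omega^{34}_x$ vanishes on every irreducible $O(d)$-subspace not isomorphic to some $\mathcal Y_\ell$. For a primary $\mathcal O$ of spin $\ell$, the *structure constant* is defined by

$$\Omega_e^{34}(\mathcal O(Y))=C^{34}_{\mathcal O}(\alpha)\,Y(e).$$

We define $\Omega^{21}$ and $C^{21}$ likewise, with $(\alpha_2,\alpha_1)$ in place of $(\alpha_3,\alpha_4)$.

**Theorem 4.2.** *Let $d\ge4$ be even and $\gamma\in(0,\sqrt{2d})$. Let $\alpha_1,\dots,\alpha_4<Q$ satisfy $\alpha_1+\alpha_2>Q$ and $\alpha_3+\alpha_4>Q$. For every $\Lambda\notin\operatorname{Re}\Sigma+\mathbb N$, as $x\to0$,*

$$\begin{aligned}&|x|^{\Delta_1+\Delta_2}\langle V_{\alpha_1}(0)V_{\alpha_2}(x)V_{\alpha_3}(e)V_{\alpha_4}(\infty)\rangle\\&\quad=\frac1{2\pi}\sum_{n,\ell}\ \mathrm{p.f.}\!\int_{P>0,\ P^2/2+n<\Lambda}\ \sum_{\mathcal O}C^{34}_{\mathcal O}(Q+iP)\,C^{21}_{\mathcal O^*}(Q-iP)\,g_{\frac{Q^2+P^2}2+n,\ell}(x)\,dP\\&\qquad+\sum_{\lambda\in\Sigma,\ \operatorname{Re}\lambda<\Lambda}|x|^{Q^2/2+\lambda}\,q_\lambda(\ln|x|,\hat x)+O\big(|x|^{Q^2/2+\Lambda}\big).\end{aligned}$$

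*Here $\mathcal O$ runs over a basis of the primaries of level $n$ and spin $\ell$ in $\mathcal F^{Q+iP}$, and $\mathcal O^*$ over the dual basis. The $q_\lambda$ are polynomials in $\ln|x|$.*

*Proof.* Apply Theorem 3.4 to $A=\Psi[V_{\alpha_4}(0)V_{\alpha_3}(e/2)]$ and $B=\Psi[V_{\alpha_1}(0)V_{\alpha_2}(\hat x/2)]$, with $|x|=e^{-t}/4$. By Lemma 2.2 and homogeneity, the left-hand side has the announced expansion, with the integrand at level $n'$ equal to

$$|x|^{(Q^2+P^2)/2+n'}\sum_f\Omega^{34}_e(f)\,\Omega^{21}_{\hat x}(f^*).$$

Choose the basis of $\mathcal F_{n'}$ adapted to Lemma 2.3. This decomposition is rational in $P$ and has no real pole.

By Lemma 4.1, the restriction of $\Omega^{34}_e$ to the Verma module of $\mathcal O$ is $C^{34}_{\mathcal O}\,w_e^{\Delta_3-\Delta_4}$, and similarly for $\Omega^{21}_{\hat x}$. So a primary of level $n$ contributes the term $k=n'-n$ of (2.8), multiplied by $C^{34}_{\mathcal O}C^{21}_{\mathcal O^*}$. Completing each block adds only terms of dimension at least $Q^2/2+\Lambda$, which fall into the error. ∎

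### 4.2 The exceptional set

**Theorem 4.3.**

1. *For every $\gamma$, one has $\Sigma\subset\{\operatorname{Re}\lambda>0\}$.*
2. *For every $\Lambda$ there is $\gamma_0(d,\Lambda)>0$ such that $\Sigma\subset\{\operatorname{Re}\lambda>\Lambda\}$ when $\gamma<\gamma_0$. In that case Theorem 4.2 holds with bounded integrands, ordinary integrals and no exceptional term.*

*Proof.* The second item is proved in Appendix A.4. For the first, take $\tau=1$. An eigenvector $u\in\mathcal H$ with $|z|\ge1$ would satisfy $\|u\|\le\|T|u|\|<\|u\|$. It remains to exclude a pole at $\lambda=0$.

Suppose that $RF$ has such a pole for some $F\ge0$. Letting $\lambda\uparrow0$, we see that its leading coefficient is, up to sign, a function $u\ge0$ with $u\neq0$ and $Tu=u$. By (3.4), $u\in\kappa\chi+\mathcal H_\beta$ for a constant $\kappa$. Also $u=Tu$ decays rapidly as $c\to+\infty$. Therefore

$$\int_{c>-L}(T^0-T)u=\mathbf E\big[(\mathbf 1_{c_0>-L}-\mathbf 1_{c_1>-L})\,u(\xi_1)\big]\ \xrightarrow[L\to\infty]{}\ \kappa\,\mathbb E[c_0-c_1]=0.$$

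But $(T^0-T)u$ is nonnegative and nonzero, a contradiction. ∎

### 4.3 The reflection relation

In two dimensions $\Psi_{iP}$ is proportional to $\Psi_{-iP}$ for every $P$. In higher dimension $\mathcal F_2$ contains the additional scalar $\Delta\delta_0$, and the corresponding channel opens at $P=2$.

**Theorem 4.4.** *The following statements hold for $P$ outside a locally finite set.*

1. *For every $\gamma$ and $0<P<2$, one has $\Psi_{iP}=S(P)\Psi_{-iP}$ with $|S(P)|=1$.*
2. *If $\gamma>2$ and $P>2$, then $\Psi_{iP}$ and $\Psi_{-iP}$ are not proportional.*

*In particular, if $\gamma>2$, then $a\mapsto\Psi_a$ has no meromorphic extension to a neighbourhood of $\pm2i$.*

*Proof.* Take $\tau=1$ and $\lambda=P^2/2$. The state $\Psi_{iP}$ is rotation invariant, and $\mathcal F_1$ has no invariant vector. So for $P<2$, formulas (3.3) and (3.4) give

$$\Psi_{iP}\in\chi\Psi^0_{iP,1}+S(P)\chi\Psi^0_{-iP,1}+\mathcal H_\beta.\tag{4.1}$$

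Then $\Psi_{iP}-S(P)\Psi_{-iP}$ is $-$-outgoing, so it vanishes. Since $\Psi_{-iP}=\overline{\Psi_{iP}}$, we get $|S|=1$.

For the second item, let $\gamma>2$ and $f=\Delta\delta_0\in\mathcal F_2$. Set

$$\Psi'=\Psi^0_{a_2,f},\qquad J(\lambda)=(W\Psi',\Psi_{a_0}).$$

*The function $J$ is meromorphic where $|\operatorname{Re}a_0|+|\operatorname{Re}a_2|<\gamma$.* The chaos has a moment of order greater than $1$. Hence, for $s>1$ close to $1$ and $c<0$, the $L^s(\mathbb P)$ norm of $W\Psi'$ is $O(e^{(\operatorname{Re}a_2+\gamma)c})$. On the other hand $\Psi_{a_0}$ is a multiple of $T_t\Psi_{a_0}$ for arbitrarily large $t$. By Lemma 2.1 it belongs to $e^{\beta\min(c,0)}L^2(dc;L^{s'}(\mathbb P))$ for all $\beta<\operatorname{Re}a_0$, where $s'$ is the conjugate exponent. This proves the claim.

Because $\gamma>2$, there is $\lambda_*<0$ at which $a_0+a_2+\gamma=0$. The region of meromorphy contains $(\lambda_*,0)$ and connects it to the upper side of $[0,\infty)$.

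*The function $J$ is not identically zero.* On $(\lambda_*,0)$ the state $\Psi_{a_0}$ is given by (2.5). Expanding $1-e^{-\mu M}$ to first order gives

$$J=\int_{-\infty}^0e^{(a_0+a_2+\gamma)c}\,(\kappa+o(1))\,dc+O(1),$$

where $o(1)$ refers to $c\to-\infty$ and $\lambda\downarrow\lambda_*$. The constant $\kappa$ is the free correlation of $V_{Q+a_0}(\infty)$, of the chaos on a shell, and of the field $f$ with weight $Q+a_2$ at the origin. Since $\gamma(Q+a_2)=d-2$ at $\lambda_*$, it is a nonzero multiple of

$$\int_{e^{-1}<|y|<1}|y|^{2-d}\,\Delta_xG(x,y)\big|_{x=0}\,dy=-(d-2)\,|\mathbb S^{d-1}|\ne0.$$

So $J$ is unbounded as $\lambda\downarrow\lambda_*$. By Proposition 3.3, the zeros of $J(\lambda+i0)$ form a locally finite set.

*Proportionality forces $J=0$.* Let $P>2$. In the channels $n\ge1$, the state $\Psi_{iP}$ contains only the frequencies $-P_n$, and $\Psi_{-iP}$ only the frequencies $+P_n$. If the two states are proportional, these components vanish and (4.1) holds.

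Put $\chi_L=\mathbf 1_{c<-L}$. Since $\chi-\chi_L$ has compact support and $T\Psi_{iP}=z\Psi_{iP}$, we have $J=((T-z)\chi_L\Psi',\Psi_{iP})$ for every $L$. By (4.1), as $L\to\infty$,

$$J=\big([T^0,\chi_L]\Psi',\ \Psi^0_{iP,1}+S\,\Psi^0_{-iP,1}\big)+o(1).$$

Each of the two free terms is independent of $L$, by the same support argument. By translation, they are also constant multiples of $e^{-iL(P_2\pm P)}$. As $P_2\ne P$, they vanish, and $J=0$. This proves the second item.

Finally, suppose that $\Psi_a$ extended meromorphically near $2i$, and hence by conjugation near $-2i$. The proportionality of $\Psi_a$ and $\Psi_{-a}$ would then continue from $P<2$ to $P>2$, contradicting the second item. ∎

## 5 Perspectives

### 5.1 Convergence

Crossing symmetry would become an equation for the structure constants if the expansion of Theorem 4.2 could be summed. This requires bounds on the resolvent as $\operatorname{Re}\lambda\to\infty$, which our method does not provide. We also do not know whether $\Sigma$ is ever non-empty.

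### 5.2 Branch points and odd dimensions

The restriction $\gamma>2$ in Theorem 4.4 makes the mixing of channels visible at first order in $\mu$. We expect the same conclusion for all $\gamma$. In odd dimension each spherical mode has infinite memory, and the compactness furnished by Lemma 2.1 would need a substitute.

## A Auxiliary computations and proofs

### A.1 Correspondence between conventions

The coupling constant of [Cer] is $b=\gamma/\sqrt{2d}$, and its weights are ours divided by $\sqrt{2d}$. Taking $\rho$ proportional to the spherical volume in (2.1) gives the correlation functions of [Cer], up to the normalization of the vertex operators, of $\mu$, and of the total mass.

### A.2 Proof of Lemma 2.1

In each mode, the law of $\xi_\tau$ given $\xi_0$ is a nondegenerate Gaussian, since the noise drives the highest derivative of a scalar linear equation. So the canonical correlations between $\omega_0$ and $\omega_\tau$ are smaller than $1$. For the same reason $c_\tau-c_0$ is, given both, a nondegenerate Gaussian whose mean is linear in finitely many coordinates.

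After rescaling time by $\ell$, the operator of the mode of degree $\ell$ converges to $(\partial_t+1)^m$. The correlations in that mode are therefore $O(e^{-\ell\tau/2})$, and its multiplicity is $O(\ell^{d-2})$. The correlations $\varrho_i$ are thus square summable, and $\sup\varrho_i\to0$ as $\tau\to\infty$.

The density of $(\omega_0,\omega_\tau)$ has $q$-th moment

$$\prod_i(1-\varrho_i^2)^{(1-q)/2}\big(1-(q-1)^2\varrho_i^2\big)^{-1/2},$$

which is finite when $(q-1)\sup\varrho_i<1$. Hölder's inequality gives the statements on $p$.

Finally $k_Y=p\,\mathbf E[Y|\xi_0,\xi_\tau]$. So the left-hand side of (2.3) is at most $\mathbf E[e^{N|c_\tau-c_0|}\,p\,|Y|^2\mid c_0=c]$. We apply Hölder's inequality once more, with $r=2(q-1)/(q-2)$. ∎

### A.3 Regularity for very negative weights

In (2.5) with $\nu=\nu_y$, the mass is $M_y=\int_{\mathbb B}w_y\,dM_X$. The weight $w_y(x)$ is $\prod_j|x-y_j|^p$ times a smooth positive function, with $p=-\alpha\gamma/k$. Assume $p\ge4k$.

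For $|\kappa|\le k$ we have $|\partial_y^\kappa w_y|\le Cw_y^{1-|\kappa|/p}$. By Hölder's inequality,

$$|\partial_y^\kappa M_y|\le CM_y^{1-|\kappa|/p}M_X(\mathbb B)^{|\kappa|/p}.$$

A derivative of order $1\le j\le k$ of $e^{-\mu M_y}$ is therefore bounded by a finite sum of terms

$$CM_y^{\,l-j/p}\,M_X(\mathbb B)^{j/p}\,e^{-\mu M_y},\qquad l\ge1.$$

Each of these is at most $CM_X(\mathbb B)^{1/4}$, and so is $1-e^{-\mu M_y}$. This bound has $L^4$ norm $Ce^{\gamma c/4}$. By the negative moments, these terms and $e^{-\mu M_y}$ itself also decay faster than any exponential as $c\to+\infty$.

The derivatives of $\Psi^0[\nu_y]$ are $e^{ac}$ times variables in $L^4(\mathbb P)$. Dominated convergence now gives the regularity and the estimate used in Proposition 3.2. ∎

### A.4 Proof of Theorem 4.3(2)

Take $\tau=1$ and fix $\varrho\in(0,1)$. We show that $Z_1\cap\{|z|>\varrho\}$ is empty for small $\gamma$. Normalize $\mu=1/|\mathbb S^{d-1}|$ and write $\mu M=v\mathcal M$, where $v=e^{\gamma c_0}$. As $\gamma\to0$, $\mathcal M$ tends to $1$ in every $L^r$, and its negative moments stay bounded by Kahane's inequality [RV].

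Let $L\ge3$ be large and $\vartheta=1/L$. Let $T^\vartheta$ be the operator with cosmological constant $\mu e^{i\vartheta}$; the Fredholm argument of Proposition 3.1 applies to it unchanged. Put

$$w=\min(v,1)^{1/2},\qquad\mathsf m=\exp\big(-e^{i\vartheta}\min(v,L)\big).$$

Below, $C$ is independent of $L$ and $\gamma$, and $o(1)$ refers to $\gamma\to0$ with $L$ fixed. We take $\varrho\le|z|\le2$ and $0<\arg z\le\pi$.

**Step 1: comparison with a model.** We have

$$\big|e^{-e^{i\vartheta}v\mathcal M}-\mathsf m\big|\le w^2\big(C|\mathcal M-1|\max(1,\mathcal M^{-1})+2e^{-0.9L}\big).$$

Since $w(c)/w(c')\le e^{\gamma|c-c'|}$, Lemma 2.1 gives

$$\|w^{-1}(T^\vartheta-\mathsf mT^0)w^{-1}\|\le Ce^{-0.9L}+o(1).\tag{A.1}$$

**Step 2: reduction to finitely many levels.** Choose $N$ with $e^{-N-1}<\varrho/4$, and consider the multipliers $U_n=\Pi_n(T^0)^j$ for $n\le N$. For a large fixed $j$,

$$\Big\|(T^0)^j-\sum_{n\le N}U_n\Big\|\le\varrho^j/2.$$

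For bounded frequencies this follows from the spectral radius formula. For large frequencies it follows from (2.7) and the Gaussian decay of $T^0(a)$.

The multipliers $U_n$ and $T^0$ are analytic with Gaussian decay in the strip $|\operatorname{Re}a|\le1$. Their kernels are therefore $O(e^{-|c-c'|})$. Since $|\mathsf m'|\le\gamma Lw^2$, each of them, say $U$, satisfies

$$\|w^{-1}[U,\mathsf m]w^{-1}\|=o(1),\qquad\|w^{\pm1}Uw^{\mp1}-U\|=o(1).$$

Let $u,g\in\mathcal H$ satisfy $(z-\mathsf mT^0)u=wg$, and put $u_n=U_nu$. Iterating the equation $j$ times gives

$$\varrho^j\|wu\|\le\sum_{n\le N}\|wu_n\|+\big(\varrho^j/2+o(1)\big)\|wu\|+C\|g\|.\tag{A.2}$$

**Step 3: dissipation.** We have $U_nT^0=A_nU_n$, where $A_n=e^{-n}e^{\partial_c^2/2}$ is self-adjoint and nonnegative for the usual scalar product of $\mathcal H$. Hence

$$(z-\mathsf mA_n)u_n=wg_n,\qquad\|g_n\|\le C\|g\|+o(1)\|wu\|.$$

Divide by $\mathsf m$ and take the scalar product with $u_n$. The argument of $z/\mathsf m$ is $\arg z+\min(v,L)\sin\vartheta$.

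If $\arg z\le2$, this argument lies in $[w^2/2L,3]$, and we take imaginary parts. If $\arg z\ge2$, it lies in $[2,\pi+1]$, and we take real parts. In both cases

$$\int|\mathsf m|^{-1}w^2|u_n|^2\le CL\int|\mathsf m|^{-1}w\,|g_n|\,|u_n|.$$

Thus $\|wu_n\|\le CLe^{L/2}\|g_n\|$. With (A.2), this gives $\|wu\|\le CLe^{L/2}\|g\|$ for small $\gamma$.

Now fix $L$ so large that $Le^{L/2}e^{-0.9L}$ is small enough, and then take $\gamma$ small. By (A.1), the same estimate holds, with a larger constant, for solutions of $(z-T^\vartheta)u=wg$. So $T^\vartheta$ has no eigenvalue in the region considered, and $w(z-T^\vartheta)^{-1}w$ is bounded there uniformly in $z$.

**Step 4: rotating back.** Let $A,B$ be finite sums of functions $e^{-(c-c')^2}F(\omega)$, with $c'\in\mathbb R$. These are dense in every $\mathcal H_\beta$.

Translating $c$ by a real number $s$ multiplies $\mu$ by $e^{\gamma s}$. The resulting identity is holomorphic in $s$ for $|\operatorname{Im}s|<\pi/2\gamma$. At $s=i\vartheta/\gamma$ it gives

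$$(A,R(z)B)=\big(A(\cdot+s),(z-T^\vartheta)^{-1}B(\cdot+s)\big),$$

first for large $z$, and then by continuation.

By Step 3 the right-hand side is bounded in our region. By complex conjugation, $(A,R(z)B)$ is also bounded in the lower half of the annulus. By density, neither $R$ nor $R_\pm$ has a pole with $|z|>\varrho$. Taking $\varrho<e^{-\Lambda}$ proves the claim on $\Sigma$, and (3.3) shows that the states, hence the integrands, are bounded. ∎

## References

[AC] J. Aguilar, J.-M. Combes, *A class of analytic perturbations for one-body Schrödinger Hamiltonians*, Comm. Math. Phys. 22 (1971).

[Cer] B. Cerclé, *Liouville Conformal Field Theory on even-dimensional spheres*, arXiv:1912.09219.

[DGZ] J. Ding, E. Gwynne, Z. Zhuang, *Tightness of exponential metrics for log-correlated Gaussian fields in arbitrary dimension*, arXiv:2310.03996.

[DHKS] L. Dello Schiavo, R. Herry, E. Kopfer, K.-T. Sturm, *Conformally invariant random fields, Liouville quantum gravity measures, and random Paneitz operators on Riemannian manifolds of even dimension*, J. London Math. Soc. 110 (2024).

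[DKRV] F. David, A. Kupiainen, R. Rhodes, V. Vargas, *Liouville quantum gravity on the Riemann sphere*, Comm. Math. Phys. 342 (2016).

[DO] F. Dolan, H. Osborn, *Conformal partial waves and the operator product expansion*, Nucl. Phys. B 678 (2004).

[EHW] T. Enright, R. Howe, N. Wallach, *A classification of unitary highest weight modules*, in Representation Theory of Reductive Groups, Progr. Math. 40 (1983).

[FP] P. Furlan, V. B. Petkova, *On some Coulomb gas integrals in higher dimensions*, arXiv:1806.03270.

[GKRV] C. Guillarmou, A. Kupiainen, R. Rhodes, V. Vargas, *Conformal bootstrap in Liouville theory*, Acta Math. 233 (2024).

[GKS] M. Gordina, E. Kopfer, K.-T. Sturm, *Semiclassical limit of Polyakov–Liouville measure and Q-curvature uniformization on even-dimensional manifolds*, arXiv:2606.14443.

[GS] I. Gohberg, E. Sigal, *An operator generalization of the logarithmic residue theorem and the theorem of Rouché*, Math. USSR-Sb. 13 (1971).

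[KRV] A. Kupiainen, R. Rhodes, V. Vargas, *Integrability of Liouville theory: proof of the DOZZ formula*, Ann. of Math. 191 (2020).

[LO] T. Levy, Y. Oz, *Liouville conformal field theories in higher dimensions*, arXiv:1804.02283.

[RV] R. Rhodes, V. Vargas, *Gaussian multiplicative chaos and applications: a review*, Probab. Surv. 11 (2014).

[Sch] J. Schwartz, *Some non-selfadjoint operators*, Comm. Pure Appl. Math. 13 (1960).
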